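\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\psp}{\vspace{0.3cm}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cF}{{\cal F}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cK}{{\cal K}}
\newcommand{\Om}{\Omega}
\newcommand{\vf}{\varphi}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\epf}{\hfill$\Box$\psp}
\begin{document}

\begin{center}{\Large\bf Polynomial Identities and the Structure}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}{\Large\bf of Simple Lie Algebras}\end{center}
\vspace{0.3cm}

\begin{center}{\Large\bf Abstract}\end{center}

{\small We prove that a simple Lie algebra over a field of characteristic 0
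satisfies a nontrivial polynomial identity if and only if it embeds in a
generalized Lie algebra of Witt type built on finitely many derivations. The
identity is arbitrary, and no grading, growth or finiteness condition is
imposed. After an extension of its centroid, such an algebra is either
finite-dimensional or dense in one of Cartan's algebras $W_n$, $S_n$,
$H_{2n}$, $K_{2n+1}$. This is the Lie analogue of Kaplansky's theorem. It
determines all the varieties generated by a simple Lie algebra of
characteristic 0.}

\section{Introduction}

Kaplansky [K] proved that a simple associative algebra with a polynomial
identity is finite-dimensional over its center. For Lie algebras this fails,
because vector fields in finitely many variables satisfy identities. If
${\cal A}$ is a commutative associative algebra and ${\cal D}\neq 0$ is a
finite-dimensional space of commuting derivations, then the {\it generalized
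Lie algebra of Witt type} ${\cal A}{\cal D}$ satisfies an identity. Passman
[P] showed that it is simple when ${\cal A}$ is ${\cal D}$-simple, and Xu [X]
constructed large families of simple algebras of the four Cartan types in this
setting. Su, Xu and Zhang [SXZ] asked how far the explicit constructions are
from being exhaustive. They classified the ${\cal D}$-simple algebras with
${\cal D}$ locally finite, together with the resulting algebras of Witt type.
All of these works take ${\cal A}$ as given. Behind them lies the question of
which abstract simple Lie algebras come from derivations in this way. A
polynomial identity is the obvious necessary condition.

Razmyslov described the simple Lie algebras with the standard identity of
degree 5 [R1] (see [PR] for prime algebras). He also proved that a finitely
generated simple Lie algebra over an algebraically closed field embeds in
formal vector fields if it satisfies all the identities of some $W_n$ [R2];
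see also [R3]. For an arbitrary identity, Zelmanov [Z2] proved local
finiteness when the adjoint representation is algebraic. Simple locally finite
algebras were studied by Bahturin and Strade [BS]. In another direction,
Mathieu [M] classified the simple $\mathbb Z$-graded Lie algebras of finite
growth. These results require particular identities, or a finiteness
condition.

In this paper we show that the necessary condition is sufficient: {\it every
simple Lie algebra of characteristic 0 with a nontrivial polynomial identity
embeds in}
$$W_n(K)=\sum_{i=1}^nK[[t_1,\dots,t_n]]\,\partial_{t_i}\eqno(1.1)$$
{\it for some $n$ and some extension field $K$} (Theorem 5.1). It follows that
the algebra has exactly the identities of a finite-dimensional simple algebra
or of one of $W_n,S_n,H_{2n},K_{2n+1}$, and that a given identity allows only
finitely many of these (Theorem 5.2). We do not classify the algebras up to
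isomorphism.

Here is an outline of the proof. We suppose that no scalar extension of the
algebra has a proper subalgebra of finite codimension. We show that Lie
polynomials then remain independent, modulo products of multilinear forms,
after linear functionals are applied to them. Combined with the identity, this
forces certain enveloping algebras to be spanned by products of bounded length
$N$. For a suitable primitive quotient, the exponential generating function
$r$ of the codimensions then obeys an inequality of the kind
$r^{(N)}\geq r^2$, which an entire function cannot do. The only way out of
this inequality produces many nilpotent elements, and it is closed by Jordan
theory.

Several ingredients are borrowed. Working modulo products of forms is the idea
of strength of Ananyan and Hochster [AH], and Lemma 2.1 is a multilinear
version of a theorem of Erman, Sam and Snowden [ESS]. The passage to
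superalgebras in Lemma 4.1 follows Zelmanov [Z3], and the use of Jordan
algebras and extremal elements follows [Z2]. Other sources are named where
they are used.

All fields have characteristic 0. Associative algebras have an identity
element, except when we speak of nilpotent ones, and simple Lie algebras are
nonabelian. For a finite set $T$ of variables, $\As(T)$ is the space of
multilinear associative polynomials in $T$, and we write $\As(n)$ if $|T|=n$.
The antipode is $f\mapsto f^*$. We shall use the following facts, which go
back to Amitsur [A]. Over an uncountable algebraically closed field $k$, and
in dimension less than $|k|$, a linear operator on a nonzero space has
nonempty spectrum, a simple module has only scalar endomorphisms, the Jacobson
radical is nil, and a nonzero commutative algebra maps onto $k$.

Section 2 contains the preliminaries. The independence theorem is proved in
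Section 3, and the bound on enveloping algebras in Section 4. Section 5
contains the main theorems.

\section{Multilinear Maps and Identities}

In this section we prove four general lemmas and then fix a hypothetical
counterexample.

Let $V_i$ $(i\in I)$ be finitely many vector spaces. For $B\subset I$, let
$\Om(B)$ be the space of all multilinear forms in $x_B=(x_i)_{i\in B}$,
$x_i\in V_i$. Forms in disjoint sets of variables can be multiplied. Let
$\Om^p(B)$ be the span of the products of $p$ forms in nonempty sets of
variables. We call the elements of $\Om^2(B)$ {\it decomposable}, and set
$H(B)=\Om(B)/\Om^2(B)$ for $B\neq\emptyset$.

A multilinear map $F$ with values in a vector space $X$ is {\it thin} if
$$F(x_I)=\sum_{j=1}^{\rho}\kappa_j(x_{B_j})\,G_j(x_{I\setminus B_j}),\qquad
\emptyset\neq B_j\subset I,\eqno(2.1)$$
where the $\kappa_j$ are scalar forms and the $G_j$ are multilinear with values
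in $X$. We allow $B_j=I$. The least such $\rho$ is the {\it width} of $F$; it
is $\infty$ if $F$ is not thin. The width does not increase if we restrict the
arguments or compose $F$ with a linear map. As subspaces have complements, it
does not change if $X$ is enlarged. In particular, using $X\subset X^{**}$, we
see that $F$ is thin if and only if $\lambda(F(x_I))$ is a decomposable form
in $x_I$ and $\lambda\in X^*$.
\psp

{\bf Lemma 2.1}. {\it For each nonempty $E\subset I$, choose forms
representing a basis of $H(E)$. The products of chosen forms over the blocks
of the partitions $\pi$ of $B$ are a basis of $\Om(B)$. Hence}
$$\Om^p(B)/\Om^{p+1}(B)=\bigoplus_{|\pi|=p}\;\bigotimes_{E\in\pi}H(E).
\eqno(2.2)$$

{\it Proof}. The products span, by induction on $|B|$. Fix $i\in B$ and write
a relation as $\sum h(x_E)c_h(x_{B\setminus E})=0$, where $h$ runs over chosen
forms involving $x_i$. By induction it suffices to show that all $c_h$ vanish.
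Otherwise take a maximal $E$ carrying a nonzero $c_h$, and give the variables
outside $E$ values at which this $c_h$ is nonzero. A term belonging to another
set $E'$ becomes a product of forms in the nonempty sets $E\cap E'$ and
$E\setminus E'$. We obtain a nontrivial relation in $H(E)$, which is absurd.
\epf

The definitions and the lemma apply equally to superspaces. In that setting
all subspaces are graded, all chosen elements are homogeneous, and we omit the
signs prescribed by the Koszul rule.

Part (1) of the next lemma and its proof are due to Razmyslov [R3]; see also
Grishkov [G2]. Part (2) is a Lie version of a result in [BMS].
\psp

{\bf Lemma 2.2}. {\it Let an associative algebra $A$ be generated by a Lie
subalgebra $\h$ on which a nonzero element of $\As(q)$ vanishes.}

(1) {\it The polynomials vanishing on $\h$ have codimension at most $b_n$ in
$\As(n)$, where $b_n$ depends only on $n$ and $q$, and $\sum b_nt^n/n!$ is
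entire.}

(2) {\it If an ideal $\rr$ of $\h$ generates a locally nilpotent associative
algebra, then $A\rr$ is a nil ideal of $A$.}
\psp

{\it Proof}. Order the variables. Call a multilinear word {\it $q$-reducible}
if it has a subword $w_1\cdots w_q$ in which every $w_i$ begins with its
greatest letter, and these first letters decrease. Substitute the left-normed
commutators on the $w_i$ into the identity. This expresses the word through
lexicographically smaller ones, so the $q$-irreducible words span. Cut such a
word before each left-to-right maximum:
$$w=(h_1u_1)(h_2u_2)\cdots(h_su_s),\qquad h_1<\cdots<h_s.\eqno(2.3)$$
The letters of $u_i$ are less than $h_i$, so $u_i$ is $(q-1)$-irreducible.
Only the empty word is 1-irreducible. Hence (1) holds with
$\sum b_nt^n/n!=\beta_q(t)$, where $\beta_1=1$ and
$\beta_q=\exp\int_0^t\beta_{q-1}$.

Let $u\in A\rr$. Moving factors from $\h$ to the left, we find finite subsets
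$Y_0\subset Y_1\subset\cdots$ of $\rr$ and a constant $\gamma$ such that $u^n$
is a left $A$-combination of products $y_1\cdots y_n$ with $y_i\in Y_{j_i}$
and $\sum j_i\leq\gamma n$. Here $j_i$ counts the commutators taken. Regard
the $y_i$ as distinct letters of weight $j_i$, ordered compatibly with weight.
It suffices to show that, for any $q$ and $\gamma$, the $q$-irreducible words
with nonzero value and average weight at most $\gamma$ have bounded length.

We use induction on $q$. In (2.3), the factors $h_iu_i$ of average weight at
most $2\gamma$ contain at least half of the letters. For these, $u_i$ is empty
or has average weight at most $4\gamma$, and so has bounded length. Thus $h_i$
has weight at most some constant $j$. The factors whose first letter has
weight at most $j$ form an initial segment of $w$. Its value is a nonzero
product of elements of $Y_j$, so its length is bounded. Hence so is that of
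$w$.
\epf

The next lemma is essentially known (cf. [BS]).
\psp

{\bf Lemma 2.3}. {\it Let $k$ be uncountable and algebraically closed, and let
$\h$ be a locally finite Lie $k$-algebra with an identity and with
$\dim\h<|k|$. If $\h$ is not locally solvable, it has a finite-dimensional
simple quotient. If $\h$ is simple, it is finite-dimensional.}
\psp

{\it Proof}. The substitution $e_{12},e_{23},\dots,e_{q,q+1}$ shows that
$sl_{q+1}$ has no multilinear identity of degree $q$. So the
finite-dimensional simple algebras with a given identity have dimension at
most some $s$. Fix a subalgebra $sl_2\subset\h$. Every finite-dimensional
subalgebra containing it has a homomorphism to $gl_s(k)$ that is nonzero on
$sl_2$. An ultraproduct gives such a homomorphism $\h\to gl_s(K)$. Adjoin to
$k$ its matrix entries and the inverse of one nonzero entry on $sl_2$, and map
this algebra onto $k$. We get a finite-dimensional nonsolvable quotient of
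$\h$. Finally, a perfect, locally finite and locally solvable algebra is
locally nilpotent, and hence is not simple.
\epf

{\bf Lemma 2.4}. {\it Let $L$ be a simple Lie algebra and $0\neq x_0\in L$.}

(1) {\it There is an $s$ with $L=\sum_{j\leq s}(\ad L)^jx_0$.}

(2) {\it Let $L$ lie in the even part of a Lie superalgebra $\g$, and set
$\p=[L,\g]$. Then $\p=[L,\p]$, and the ideal generated by $L$ is
$\p+[\p,\p]$. In particular, $L$ generates this algebra as an ideal of
itself.}
\psp

{\it Proof}. Set $F_s=\sum_{j\leq s}(\ad L)^jx_0$ and choose $t$ with
$x_0\in[F_t,F_t]$. Let $G$ be the subalgebra generated by $F_{2t+1}$, and put
$$G^{(j)}=\{a\in L\mid(\ad L)^ia\subset G\mbox{ for }0\leq i\leq j\}.
\eqno(2.4)$$
Then $[G^{(i)},G^{(j)}]\subset G^{(i+j)}$ and $x_0\in G^{(2t+1)}$. If
$x_0\in G^{(j)}$ with $j>2t$, then $F_t\subset G^{(j-t)}$, and so
$x_0\in G^{(2j-2t)}\subset G^{(j+1)}$. Thus $x_0$ lies in every $G^{(j)}$,
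which gives $G=L$. Hence $L=[L,L]=[F_{2t+1},L]\subset F_{2t+2}$.

In (2), $\p=[L,\p]$ because $L$ is perfect. The formula
$[[x,a],b]=[x,[a,b]]-[a,[x,b]]$, with $x\in L$, $a\in\p$, $b\in\g$, gives
$[\p,\g]\subset\p+[\p,\p]$. Also $[[\p,\p],\g]\subset[\p,\g]$.
\epf

A simple Lie algebra remains simple under any field extension of its centroid.
From now until the end of the proof of Theorem 5.1, we make the following
assumption, which will lead to a contradiction.
\psp

(H) {\it $L$ is a simple Lie algebra with centroid $k$ and with a nontrivial
multilinear identity of degree $q$. For no extension field $K$ of $k$ does
$L_K=K\otimes_kL$ have a proper subalgebra of finite codimension.}
\psp

In particular $\dim L=\infty$. Let $Q(n)$ be the space of multilinear Lie
polynomials of degree $n$ that are thin as maps $L^n\to L$. Its dimension is
at most $(n-1)!$ and does not decrease when $k$ is extended. After extending
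$k$, we may therefore assume that
$$\mbox{the thin multilinear Lie polynomials of }L_K\mbox{ are those of }
K\otimes Q(n)\eqno(2.5)$$
for all $K$ and $n$. We may also assume that $k$ is algebraically closed and
$|k|>\dim L$. By Lemma 2.3, $L$ is not locally finite. Consequently,
$$L\mbox{ has no nonzero representation by operators of finite rank.}
\eqno(2.6)$$

The spaces $Q(n)$ are closed under permuting the variables, substituting a
commutator for a variable, and bracketing with a new variable. So they are the
multilinear identities of a variety. Let $\cF$ be its free algebra of
countable rank, $\cU$ the enveloping algebra of $\cF$, and $\cF(T)$, $\cU(T)$
their multilinear components. Scalars are extended when necessary.

A Lie superalgebra $\g$ over an extension field $K$ of $k$ is called an
{\it $L$-algebra} if its even part contains $L$, if $L$ generates $\g$ as an
ideal, and if every element of every $Q(n)$ is thin on $\g$.
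\psp

{\bf Lemma 2.5}. {\it An $L$-algebra $\g$ is perfect and has no proper
subalgebra of finite codimension. So if $a$ is a vector in a $\g$-module and
$\dim\g a<\infty$, then $\g a=0$.}
\psp

{\it Proof}. By Lemma 2.4, $\g=\p+[\p,\p]$, so $\g$ is perfect. Let $\h$ be a
subalgebra of finite codimension. By (H), $L_K\subset\h$ and $L_K$ acts
trivially on $\g/\h$. Hence $\p\subset\h$ and $\h=\g$.
\epf

\section{Independence of Lie Polynomials}

In this section $\g$ is an $L$-algebra over $K$. A module is {\it trivial} if
$\g$ acts on it by zero. For $f\in\As(n)$, a vector $a$ of a module is
{\it $f$-thin} if the map $(z_1,\dots,z_n)\mapsto f(z)a$ on $\g^n$ is thin.
This depends only on the image of $f$ in $\cU(n)$. The formula
$$yf(z)a=f(z)ya+\sum_jf(\dots,[y,z_j],\dots)a\eqno(3.1)$$
shows that the $f$-thin vectors form a submodule. A module is $f$-thin if all
its vectors are.
\psp

{\bf Theorem 3.1}. (1) {\it Let $g_1,\dots,g_r$ be multilinear Lie polynomials
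that are linearly independent in $\cF(n)$, and let $\vf_i\in\g^*$. If
$\sum\vf_i\circ g_i$ is decomposable, then all $\vf_i$ are zero.}

(2) {\it Let $\g$ act by derivations on an associative superalgebra $C$, and
let $\chi:C\to K$ be a homomorphism. If $\chi\in C^*$ is $f$-thin for some
$0\neq f\in\cU(n)$, then $\chi(\g C)=0$.}
\psp

Let $e$ be the least $n$ for which (1) fails, with $e=\infty$ if there is
none. Clearly $e\geq2$. We need three lemmas.

Let $V_i$ $(i\in I)$ be $\g$-modules. Besides the variables $x_i\in V_i$, we
use variables $z,z',z_1,z_2,\dots$ ranging over $\g$. The letters $B,E$ denote
subsets of $I$, and $T$ denotes a set of $z$-variables. For a form $h$ not
involving $z$, let $d_zh$ be $z\cdot h$, regarded as a form with the
additional variable $z$. Here $z$ acts on the $x$-variables only. Then $d_z$
is a derivation, and
$$d_zd_{z'}-d_{z'}d_z=d_{[z,z']}.\eqno(3.2)$$
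For $f\in\As(n)$, put $d_f=f(d_{z_1},\dots,d_{z_n})$.

Consider the sets $\cK$ of forms in nonempty sets of $x$-variables with the
following two properties. The members of $\cK$ are linearly independent modulo
decomposable forms. Each member lies in a finite subset of $\cK$ that
generates a $\g$-stable ideal of $\bigoplus_{B\subset I}\Om(B)$. By Zorn's
lemma, fix a maximal such $\cK$. A bar denotes passage to the quotient by the
ideal that $\cK$ generates among the forms in all the variables. We may
include $\cK$ among the chosen forms of Lemma 2.1, so (2.2) holds for
$\bar\Om$ and $\bar H$. The operators $d_z$ act on both. By maximality,
$$h\in\bar\Om(B),\quad d_zh=0\mbox{ in }\bar\Om\quad\Longrightarrow\quad
h=0\mbox{ in }\bar H(B),\eqno(3.3)$$
since otherwise a representative of $h$ could be added to $\cK$.
\psp

{\bf Lemma 3.2}. {\it The map $d_z:\bar H(B)\to\bar H(B\cup\{z\})$ is
injective.}
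\psp

{\it Proof}. We use induction on $|B|$. Let $d_zh\in\bar\Om^p$ with $p\geq2$.
It suffices to find a decomposable $\Phi$ with
$d_z(h-\Phi)\in\bar\Om^{p+1}$, because after finitely many such steps (3.3)
applies.

By (2.2), write the class of $d_zh$ modulo $\bar\Om^{p+1}$ as
$\sum\theta_{\pi,E}(z)$. Here $\pi$ is a partition of $B$, and $E\in\pi$ is
the block to which $z$ is attached, with $E=\emptyset$ if $z$ is a block by
itself. For $\pi=\{B\}$, the only possible term has $p=2$, $E=\emptyset$ and
the form $\sum\alpha_i(z)h_i$. All other terms of $d_zh$ become decomposable
when $z$ is given a value. So $\g h$ is finite-dimensional in $\bar H(B)$. By
Lemma 2.5 it is zero, and this term vanishes.

Now let $|\pi|\geq2$. Write $d_z^E$ for $d_z$ acting on the factor
$\bar H(E)$, with $d_z^\emptyset=0$. For $E\in\pi$ it is injective by
induction. Apply (3.2) to $h$, and compare modulo $\bar\Om^{p+1}$ the
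components in which $z$ and $z'$ lie in different blocks. The right side has
none. Hence
$$d_{z'}^{E'}\theta_{\pi,E}(z)=d_z^E\theta_{\pi,E'}(z')\qquad
(E'\in\pi,\ E\neq E').\eqno(3.4)$$
This gives $\theta_{\pi,\emptyset}=0$. Fix $E\in\pi$, and let $\Phi_\pi$ be
the image of $\theta_{\pi,E}$ under a left inverse of $d^E$ on that factor.
Applying the left inverse to (3.4) gives $\theta_{\pi,E'}=d^{E'}\Phi_\pi$ for
$E'\neq E$. Then (3.4) and the injectivity of $d^{E'}$ give
$\theta_{\pi,E}=d^E\Phi_\pi$ as well. Take for $\Phi$ a representative of
$\sum_\pi\Phi_\pi$.
\epf

{\bf Lemma 3.3}. {\it If $0<|T|<e$, then $g\otimes h\mapsto d_gh$ is an
injective map $\cF(T)\otimes\bar H(B)\to\bar H(B\cup T)$.}
\psp

{\it Proof}. Suppose that $\sum d_{g_i}h_i$ vanishes in $\bar H(B\cup T)$,
where the Lie polynomials $g_i$ are independent in $\cF(T)$ and
$h_i\in\Om(B)$. Since members of $\cK$ involve no $z$-variable, this form is
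decomposable in $\Om$. Write it as a finite sum of products of two forms, and
let $\beta_j\in\Om(B_j)$ be the factors that involve no $z$-variable. Let
$\Theta\subset\bigotimes_{i\in B}V_i$ be the common kernel of the contractions
with the $\beta_j$.

For $t\in\Theta$, put $\vf_i(y)=(y\cdot h_i)(t)$. Evaluation at $t$ kills the
products containing a $\beta_j$, so $\sum\vf_i\circ g_i$ is decomposable. As
$|T|<e$, all $\vf_i$ vanish. Thus $d_zh_i$ vanishes on $\g\otimes\Theta$, and
hence factors through the contractions. This says that
$d_zh_i=\sum_j\beta_j\omega_{ij}$ for forms $\omega_{ij}$ involving $z$. By
Lemma 3.2, $h_i=0$ in $\bar H(B)$.
\epf

The {\it $E$-components} of a tensor in $\bigotimes_{E\in\pi}\bar H(E)$ are
the elements of $\bar H(E)$ obtained by applying functionals to the other
factors.
\psp

{\bf Lemma 3.4}. {\it Let $0\neq f\in\cU(T)$ with $0<|T|<e$, and let
$h\in\Om(I)$ be $f$-thin. Suppose that the image of $h$ lies in
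$\bar\Om^p(I)$, where $p\geq2$. Let $w$ be its component in (2.2) at a
partition $\pi$, and let $E\in\pi$. Then there are $T''\subsetneq T$ and
$0\neq f''\in\cU(T'')$ such that $d_{f''}a=0$ in $\bar H(E\cup T'')$ for every
$E$-component $a$ of $w$.}
\psp

{\it Proof}. Choose a minimal nonempty $T'\subset T$ such that the coproduct
of $f$ has a nonzero component in $\cU(T')\otimes\cU(T'')$, where
$T''=T\setminus T'$. By coassociativity and minimality, the left factors of
this component are primitive. So it equals $\sum g_i\otimes f_i$, with
independent $g_i\in\cF(T')$ and nonzero $f_i$.

Choose another block $E'\in\pi$. Form a partition of $I\cup T$ by attaching
$T'$ to $E'$ and $T''$ to $E$. By the Leibniz rule, the component of
$d_fh\in\bar\Om^p$ at this partition is $\sum d_{g_i}^{E'}d_{f_i}^Ew$. On the
other hand, $h$ is $f$-thin, so $d_fh$ lies in the ideal generated by the
forms in $z$-variables alone. Our partition has no block of that kind, so the
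component is zero. By Lemma 3.3, $d_{f_i}^Ew=0$ for each $i$. Take $f''=f_1$.
\epf

{\it Proof of Theorem 3.1}. (1) A counterexample survives extension of
scalars. So assume that $K$ is algebraically closed, $|K|>\dim\g$ and
$e<\infty$.

We first find $0\neq g\in\cF(e)$ and a nontrivial $g$-thin module. Choose a
subspace $X\subset\cF(e)$ of least dimension for which there exist a module
$M$ and a nontrivial submodule $N\subset X\otimes M$ such that
$$\sum g_i(z)a_i\mbox{ is thin for all }\sum g_i\otimes a_i\in N.\eqno(3.5)$$
Here $\g$ acts on the second factor. Such data exist with $M=\g^*$. Indeed,
the tuples $(\vf_i)$ with $\sum\vf_i\circ g_i$ decomposable form a submodule,
and $\g^*$ has no nonzero invariants. These tuples satisfy (3.5), because
$[y,g_i(z)]=\sum_jg_i(\dots,[y,z_j],\dots)$.

We may take $N$ cyclic and $M$ spanned by the components of $N$. Replace $N,M$
by $\g N,\g M$, and then factor out the invariants of $M$. Since $\g$ is
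perfect, we now have $M=\g M\neq0$ and $M^\g=0$. For $0\neq\xi\in X^*$, let
$p_\xi:N\to M$ be the contraction. Its kernel lies in $\ker\xi\otimes M$, and
the image of $N$ in $X\otimes\operatorname{coker}p_\xi$ lies in
$\ker\xi\otimes\operatorname{coker}p_\xi$. By the minimality of $X$, $p_\xi$
is bijective. If $\xi,\eta$ were independent, $p_\eta^{-1}p_\xi$ would have
empty spectrum, although $\dim N<|K|$. Hence $X=Kg$, and $M$ is $g$-thin. We
fix a Lie polynomial representing $g$.

Let $0\neq a\in M$, so that $\dim\g a=\infty$. In an expression (2.1) for
$g(z)a$, finitely many of the $G_j$ are constant vectors. Choose
$\lambda\in M^*$ that kills these vectors but not $\g a$. Then
$y\mapsto\lambda(ya)$ is a nonzero element of the module
$$Z=\{\vf\in\g^*\mid\vf\circ g\mbox{ is decomposable}\}.\eqno(3.6)$$
As above, $Z$ is nontrivial and $g$-thin. Write
$g=f_0(\ad z_1,\dots,\ad z_{e-1})z_e$. Then $f_0\neq0$ in $\cU(e-1)$, and $Z$
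is $f_0^*$-thin.

We now choose a new nontrivial $g$-thin module $M$, which is $f$-thin for a
nonzero multilinear $f\in\cU$ of the least possible degree. By the last
paragraph, $0<\deg f<e$. Let $I=\{0,1,\dots,e\}$, $V_0=M^*$ and
$V_1=\cdots=V_e=\g$. We have a homomorphism of modules
$$F:M\to\Om^2(I),\qquad
F(a)(\lambda,x_1,\dots,x_e)=\lambda(g(x)a).\eqno(3.7)$$
We claim that its image in $\bar\Om(I)$ is a trivial module.

Otherwise, since $\g$ is perfect, some factor of the filtration of this image
by the $\bar\Om^p$ is nontrivial. So there is an $h=F(a)$ as in Lemma 3.4 with
$w$ not invariant. For some block $E$, some $E$-component of $w$ is not
invariant. Write $w=\sum a_j\otimes b_j$ with $a_j\in\bar H(E)$ and with the
$b_j$ independent. The vector $w$ lies in a subquotient of $M$, so
$$g(z)w=\sum g(z)a_j\otimes b_j+\sum a_j\otimes g(z)b_j\eqno(3.8)$$
is thin. Applying functionals dual to the $b_j$, we see that each $a_j$ is
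$g$-thin. By Lemma 3.4, $d_{f''}a_j=0$ in $\bar H(E\cup T'')$. In a
decomposition of this form, the terms containing a member of $\cK$, and those
with $x$-variables in both factors, vanish in $\bar H(E)$ for all values of
the $z$-variables. Hence each $a_j$ is $f''$-thin. The $a_j$ thus generate a
nontrivial module that contradicts the minimality of $\deg f$. This proves the
claim.

Choose a noninvariant $a\in\g M$, and let $M_1$ be the submodule it generates.
By the claim, $F(a)$ lies in a $\g$-stable ideal generated by finitely many
$\kappa_j\in\cK$. Then so does $F(M_1)$, and
$$F(b)=\sum_j\kappa_j\Psi_j(b)\qquad(b\in M_1),\eqno(3.9)$$
with $\Psi_j$ linear in $b$. For fixed $x_1,\dots,x_e$, each term is a map
$M_1\to M^{**}$, which we compose with a projection onto $M_1$. If $\kappa_j$
involves $\lambda$, this operator has rank at most one. Otherwise $\kappa_j$
is a scalar form in some of $x_1,\dots,x_e$. So $g$ is thin as a map from
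$\g^e$ to $\End M_1$ modulo the operators of finite rank. Now $L$ acts
nontrivially on $M_1$, so by (2.6) $L_K$ embeds in this quotient. Thus $g$ is
thin on $L_K$, and $g=0$ in $\cF(e)$ by (2.5). This contradiction proves (1).

(2) We now have $e=\infty$. Suppose that $\chi$ is not invariant, and take $f$
of least degree. Let $I=\{1,2\}$ and $V_1=V_2=C$. The dual of multiplication
is a homomorphism of modules, so $h=\chi(x_1x_2)=\chi(x_1)\chi(x_2)$ is
$f$-thin. The members of $\cK$ in one variable lie in finite-dimensional
submodules, so they are invariant. Hence $\chi\neq0$ in each $\bar H(\{i\})$.
Lemma 3.4 gives $d_{f''}\chi=0$ in $\bar H(\{1\}\cup T'')$. Thus
$T''\neq\emptyset$ and $d_{f''}\chi$ is decomposable. This means that $\chi$
is $f''$-thin, contrary to the choice of $f$.
\epf

\section{Enveloping Algebras of Bounded Length}

In this section we combine Theorem 3.1 with the identity of $L$.

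Let $S_0$ be the associative algebra generated by $\ad L$, modulo its
operators of finite rank. By (2.6), $L\subset S_0$. Consider an associative
$k$-algebra $S$ with a Lie subalgebra $\g$. We call $(S,\g)$ {\it admissible}
if the following hold:

(i) $\g$ contains $L$ and is generated by it as an ideal, and
$\dim\g=\dim L$;

(ii) for all $n$ and $f\in\As(n)$, the width of $f:\g^n\to S$ is at most that
of $f:L^n\to S_0$.

\noindent In particular, $\g$ is an $L$-algebra and satisfies the identity in
(H).

Let $\Lambda$ be the Grassmann algebra on countably many generators.
\psp

{\bf Lemma 4.1}. {\it For all $r,m$ there is an $N$ with the following
property. Let $\omega$ be a multilinear map from $V_1\times\cdots\times V_r$
to a commutative algebra, and suppose that some product of $N$ values of
$\omega$ is nonzero. Then $\omega(v_1,\dots,v_r)^m\neq0$ for some homogeneous
$v_j\in\Lambda\otimes V_j$.}
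\psp

{\it Proof}. For a finite set $D$, consider the multilinear map
$\omega_D=\prod_{i\in D}\omega(v_{1i},\dots,v_{ri})$. Let $\epsilon_j(D)$
denote the symmetrization or the antisymmetrization in the variables $v_{ji}$,
$i\in D$. Suppose that $\epsilon_1(D)\cdots\epsilon_{j-1}(D)\omega_D\neq0$ and
$|D|\geq l^2$. A Young diagram with $|D|$ boxes has a row or a column of
length at least $l$. So this map is not killed by $\epsilon_j(D')$, for one of
the two kinds and some $D'\subset D$ of size $l$. Each $\epsilon_i(D)$ factors
through $\epsilon_i(D')$, and $\omega_D=\omega_{D'}\omega_{D\setminus D'}$.
Hence $\epsilon_1(D')\cdots\epsilon_j(D')\omega_{D'}\neq0$.

Starting from $N=m^{2^r}$, we reach a set $D$ of size $m$ and vectors $v_{ji}$
at which $\epsilon_1(D)\cdots\epsilon_r(D)\omega_D\neq0$. Put
$v_j=\sum_i\xi_{ji}\otimes v_{ji}$. Here the $\xi_{ji}$ are monomials of
positive degree in disjoint sets of generators, which are even if $\epsilon_j$
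is a symmetrization and odd otherwise. Then $\omega(v_1,\dots,v_r)^m$ is
$\pm\prod\xi_{ji}$ times this nonzero value.
\epf

{\bf Theorem 4.2}. {\it There is an $N\geq1$ such that, for every admissible
pair $(S,\g)$:}

(1) {\it if $\n$ is an ideal of $\g$ with $[\g,\n]=\n$, the subalgebra of $S$
generated by $\n$ is $\sum_{j\leq N}\n^j$;}

(2) {\it the subalgebra of $\End S$ generated by $\ad\g$ is
$\sum_{j\leq N}(\ad\g)^j$.}
\psp

{\it Proof}. Set $c(t)=\sum\dim\cF(n)t^n/n!$, which is entire by Lemma 2.2.
By the Poincar\'e--Birkhoff--Witt theorem, the corresponding series of $\cU$
is $\exp c(t)$.

Let $J_1(n)\subset\As(n)$ consist of the polynomials that are thin as maps
$L^n\to S_0$. If $f(\ad z)z_{n+1}\in Q(n+1)$, then $f\in J_1(n)$, because the
terms of (2.1) whose scalar form involves $z_{n+1}$ are operators of finite
rank. So the exponential generating function of the codimensions of $J_1$ is
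coefficientwise at most $c'(t)$.

Write the coproduct of $f$ as $\sum f_{(1)}\otimes f_{(2)}$, and let
$J_{i+1}(T)$ be the kernel of
$$\As(T)\to\bigoplus_{T=T'\sqcup T''}\frac{\As(T')}{J_i(T')}\otimes
\frac{\As(T'')}{J_i(T'')},\qquad f\mapsto\sum f_{(1)}\otimes f_{(2)}^*.
\eqno(4.1)$$
Then $J_3\subset J_2$, and the generating function of the codimensions of
$J_3$ is at most $c'(t)^4$. If $J_3$ had zero image in $\cU$, we would have
$\exp c\leq(c')^4$ on $[0,\infty)$. The positive function $\exp(-c/4)$ would
then have derivative at most $-1/4$ there, which is impossible. So fix
$f\in J_3(n)$ with nonzero image in $\cU(n)$.

We have $f(\ad z)s=\sum f_{(1)}(z)\,s\,f_{(2)}^*(z)$. Applying this twice, we
find a number $\rho$, independent of the admissible pair, such that $f$ has
width at most $\rho$ as an operator on the $\g$-modules $S$ and $\End S$.

Filter the algebra in (1) or (2) by the length of products, and let $C$ be the
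associated graded algebra. It is commutative, $\g$ acts on it by derivations,
and its component of degree one lies in $\g C$. Moreover $f:\g^n\to\End C$ has
width at most $\rho$, since the same scalar forms serve for all subquotients.
It suffices to prove that $(\g C)^N=0$ with $N$ independent of all choices.

Suppose not. By Lemma 2.4, $\g C=[L,\g]C$ is spanned by the values of the maps
$$\omega_j(y_0,\dots,y_j,u)=[y_0,[y_1,\dots[y_j,x_0]\dots]]\cdot u,
\qquad 0\leq j\leq s,\eqno(4.2)$$
where $y_i\in\g$ and $u\in C$. By Lemma 4.1, there is a sequence $(\g_m,C_m)$
as above, with homogeneous arguments $v_m$ over $\Lambda$, such that
$\omega_j(v_m)^m\neq0$. Passing to a subsequence, we may assume that $j$ and
the parities of the arguments are fixed. Then $(\omega_j(v_m))_m$ is a
nonnilpotent, hence even, element of the supercommutative ring
$\prod_m(\Lambda\otimes C_m)$. Choose a homomorphism $\chi$ from this ring to
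a field $K$ that does not kill it.

Through $\chi$, $K$ is an algebra over $\prod_m\Lambda$. For a sequence of
$k$-spaces $X_m$, define the $K$-superspace
$$X^\natural=K\otimes_{\prod\Lambda}\prod_m(\Lambda\otimes X_m).\eqno(4.3)$$
Sequences of multilinear maps induce multilinear maps, compatibly with
composition, and $k^\natural=K$. So maps of bounded width induce thin maps.
Thus $\g^\natural$ is a Lie superalgebra on which all elements of the $Q(n)$
are thin. It acts by derivations on $C^\natural$, and $\chi$ induces a
homomorphism $C^\natural\to K$ that is $f^*$-thin.

Let $\g_*$ be the ideal of $\g^\natural$ generated by the diagonal image of
$L$. By (4.2), $\chi(\g_*C^\natural)\neq0$. In particular $L$ embeds in
$\g_*$, and $\g_*$ is an $L$-algebra by Lemma 2.4(2). This contradicts Theorem
3.1(2).
\epf

{\bf Corollary 4.3}. {\it Let $(S,\g)$ be admissible, and let $R$ be an
associative or Lie subalgebra of $S$ with $[\g,R]\subset R$. If $\fa$ is an
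ideal of $R$ and $R/\fa$ has no nonzero nilpotent ideals, then
$[\g,\fa]\subset\fa$.}
\psp

{\it Proof}. Let $d\in\ad\g$, $n=N+1$ and $a_1,\dots,a_n\in\fa$. For the
product of $R$, we have $d^n(a_1\cdots a_n)\equiv n!\,(da_1)\cdots(da_n)$
modulo $\fa$. By Theorem 4.2(2), the left side is a sum of products in which
some $a_i$ is not differentiated, so it lies in $\fa$. Hence the ideal
$(\fa+d\fa)/\fa$ is nilpotent.
\epf

\section{Simple Lie Algebras with a Polynomial Identity}

In this section we prove the main theorems. We first recall some known facts;
a general reference is [F]. An element $w$ of a Lie algebra $\h$ is a {\it
sandwich} if $(\ad w)^2=0$, and is {\it extremal} if $(\ad w)^2\h\subset kw$.
A Lie algebra is {\it nondegenerate} if it has no nonzero sandwich. A Jordan
algebra is {\it nondegenerate} if its quadratic operator $U_a$ is nonzero for
all $a\neq0$. In characteristic 0 the following hold.

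\begin{description}
\item[(F1)] The ideal generated by a sandwich is locally nilpotent [G1].

\item[(F2)] A Lie algebra with a nonzero ad-nilpotent element has an element
$a\neq0$ with $(\ad a)^3=0$ [Ko].

\item[(F3)] If $(\ad a)^3=0$, then $\h/\ker(\ad a)^2$ is a Jordan algebra
under $x\circ y=\frac12[[x,a],y]$, and is nondegenerate if $\h$ is. Its
operator $U_x$ is induced by $\frac14(\ad x)^2(\ad a)^2$. For
$w=(\ad a)^2x$, one has $(\ad w)^2=(\ad a)^2(\ad x)^2(\ad a)^2$ [FGG].

\item[(F4)] A nondegenerate Jordan algebra has no nonzero nil ideal of bounded
index [Z1]. If every element of a unital Jordan algebra is a scalar plus a
nilpotent, then the nilpotent elements form an ideal [Mc].

\item[(F5)] An extremal element $w$ that is not a sandwich lies in an
$sl_2$-triple $(w,h,w')$ for which $\ad h$ defines a grading
$\h=\bigoplus_{|i|\leq2}\h_i$, with $\h_2=kw$ and $\h_{-2}=kw'$ [F]. Finitely
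many extremal elements generate a finite-dimensional algebra [ZK], [CSUW].
\end{description}

{\bf Theorem 5.1}. {\it Let $L$ be a simple Lie algebra over a field of
characteristic 0, with centroid $\Gamma$. The following are equivalent.}

(a) {\it $L$ satisfies a nontrivial polynomial identity.}

(b) {\it For some extension field $K$ of $\Gamma$, $K\otimes_\Gamma L$ has a
proper subalgebra of finite codimension.}

(c) {\it $L$ embeds in $W_n(K)$ for some $n$ and some extension field $K$.}

(d) {\it $L$ embeds in ${\cal A}{\cal D}$ for some commutative associative
algebra ${\cal A}$ and some finite-dimensional space ${\cal D}$ of commuting
derivations.}

(e) {\it For some $m$, $L$ satisfies the standard identity}
$$\sum_{\sigma}\operatorname{sgn}(\sigma)\ad x_{\sigma(1)}\cdots
\ad x_{\sigma(m)}=0.\eqno(5.1)$$

{\it Proof}. The realization theorem [B] gives a nonzero homomorphism to
$W_n(K)$ from any Lie $K$-algebra with a subalgebra of codimension $n\geq1$.
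So (b) implies (c), and (c) clearly implies (d). In (d), let
$\partial_1,\dots,\partial_n$ be a basis of ${\cal D}$ and write
$x_i=\sum_ju_{ij}\partial_j$. The left side of (5.1) is a combination of
determinants $\det(\partial^\alpha u_{ij})$, whose columns are indexed by $m$
distinct pairs $(\alpha,j)$ with $\sum|\alpha|\leq m$. There is no such family
if $m>2n(n+1)$. So (d) implies (e), and (e) implies (a).

It remains to prove that (a) implies (b), that is, to refute (H).
\psp

{\it Step 1. Primitive quotients}. A {\it datum} is a quadruple $(S,\g,\n,P)$
of the following kind. The pair $(S,\g)$ is admissible, $\n=[\g,\n]$ is an
ideal of $\g$, and $P$ is a primitive ideal of the algebra $R$ generated by
$\n$, with $\n\not\subset P$. We write $A=R/P$, and $\h$ for the image of $\n$
in $A$.

There is a datum $(S_0,L,L,P)$. Otherwise $L$ would lie in the Jacobson
radical of $S_0$, which is nil. Then every $\ad x$ would have a power of
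finite rank, and so would be algebraic. By Zelmanov's theorem [Z2], a Lie
algebra with an identity and with algebraic adjoint representation is locally
finite, and $L$ is not.

For a datum, let $r_n$ and $\bar r_n$ be the codimensions in $\As(n)$ of the
polynomials that are, respectively, zero and thin as maps $\n^n\to A$. Then
$\bar r_n\leq r_n\leq b_n$ by Lemma 2.2. We claim that there is an $n_0$ such
that
$$\mbox{every datum has }\bar r_n<r_n\mbox{ for some }n\leq n_0.\eqno(5.2)$$

The algebra $A$ is dense in $\End_kM$ for a faithful simple module $M$. If
$\sum a_iub_i=0$ for all $u\in A$, then the same holds for all $u\in\End_kM$.
Taking $u$ of rank one gives $\sum a_i\otimes b_i=0$. This is the familiar
fact that
$$A\otimes A^{\rm op}\mbox{ acts faithfully on }A.\eqno(5.3)$$
Also $1=r_0\leq r_1\leq\cdots$, because $f(z)\h=0$ implies $f(z)=0$ in the
prime algebra $A$.

Let ${\cal P}(T)$ be $\As(T)$ modulo the polynomials vanishing on $\h$, and
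suppose that $\bar r_i=r_i$ for all $i\leq n=|T|$. With new variables $y_i$,
consider the map
$$\bigoplus_{T=T'\sqcup T''}{\cal P}(T')\otimes{\cal P}(T'')\to
\bigoplus_{j=0}^N{\cal P}(n+j),\qquad
f'\otimes f''\mapsto(f'y_1\cdots y_jf'')_j.\eqno(5.4)$$
Let $\sum f'\otimes f''$ be in its kernel. By Theorem 4.2(1) and (5.3),
$\sum\lambda'(f'(z_{T'}))\lambda''(f''(z_{T''}))=0$ for all $z_i\in\n$ and
$\lambda',\lambda''\in A^*$. By assumption, a basis of ${\cal P}(T')$ gives
forms $\lambda'(f'(z_{T'}))$ that are independent modulo decomposable forms,
and likewise for $T''$. So (5.4) is injective by Lemma 2.1. For $n=2m$ we get
$$(N+1)\,r_{2m+N}\geq\binom{2m}{m}r_m^2.\eqno(5.5)$$
Put $m_i=N(2^i-1)$ and $s_i=r_{m_i}/m_i!$. As long as (5.5) holds,
$s_{i+1}\geq s_i^2/((N+1)m_{i+1}^N)$. Since $s_0=1$, this gives
$$s_i\geq\exp(-2^i\gamma),\qquad
\gamma=\sum_{j\geq1}2^{-j}\log((N+1)m_j^N)<\infty.\eqno(5.6)$$
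But $\sum b_nt^n/n!$ is entire, so $b_{m_i}/m_i!<\exp(-2^i\gamma)$ for some
$i$ depending only on $q$ and $N$. Thus (5.2) holds with $n_0=m_i$.
\psp

{\it Step 2. Nilpotent elements}. Fix a datum for which $\sum_{n\leq n_0}r_n$
is minimal. We claim:
\psp

$(*)$ {\it For each $a\in\g$ there are $l,\rho$ such that every subspace of
$\n$ of dimension greater than $\rho$ contains an element $x\neq0$ with
$[a,x]^l=0$ in $A$.}
\psp

For a $k$-space $X$, let
$\Pol(X)=\bigoplus_j\operatorname{Hom}(\operatorname{Sym}^j\n,X)$ be the space
of polynomial maps $\n\to X$, and set
$$\hat X=\Pol(X)/\Pol_{>0}(k)\Pol(X).\eqno(5.7)$$
This is a graded space with $X$ in degree zero, and $\hat k=k$. The
construction preserves inclusions. Multilinear maps extend to it compatibly
with composition, so their widths do not increase. A scalar form extends to
one that vanishes as soon as an argument has positive degree. Hence a thin map
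extends to one that vanishes when all its arguments have positive degree.

Let $y\in\hat\n$ be the class of the identity map of $\n$. Let
$\tilde\g\subset\hat\g$ be the subalgebra generated by $\g$ and $y$. Let $\g'$
and $\tilde\n$ be its ideals generated by $L$ and by $y$, and put
$\n'=[\g',\tilde\n]$. By Lemma 2.4(2), $(\hat S,\g')$ is admissible. Since
$\g'$ is perfect, $[\g',\n']=\n'$. Moreover $\n'$ lies in the part of
$\hat\n$ of positive degree, and contains $[a,y]$. The algebra $R'$ generated
by $\n'$ lies in $\hat R$, and so maps to $\hat A$.

Suppose that $[a,y]$ is not nilpotent in $\hat A$. The image of $R'$ has nil
Jacobson radical, so some primitive ideal $P'$ of $R'$ contains the kernel of
$R'\to\hat A$ but not $[a,y]$. Then $(\hat S,\g',\n',P')$ is a datum. Every
polynomial that is thin as a map $\n^n\to A$ vanishes on $\n'$ modulo $P'$. So
the new datum has $r_n'\leq\bar r_n$ for all $n$. By (5.2), this contradicts
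minimality.

Therefore $[a,x]^l=\sum_{i=1}^\rho\kappa_i(x)G_i(x)$ in $A$ for all $x\in\n$,
where the $\kappa_i$ are homogeneous scalar polynomials of positive degree.
They have a common nonzero root in any subspace of dimension greater than
$\rho$. This proves $(*)$.
\psp

{\it Step 3. The algebra $\bar\h=(\h+k)/k$ is nonzero and nondegenerate}. By
Corollary 4.3, $P$ is $\g$-stable, so $\g$ acts on $A$ by derivations. As
$\h=[\g,\h]\neq0$, we have $\h\not\subset k$.

Let $a\in\h+k$ represent a sandwich of $\bar\h$. Then $(\ad a)^3\h=0$, so
$\ad a$ is nilpotent on $A=\sum_{j\leq N}\h^j$. By (5.3),
$a\otimes1-1\otimes a$ is nilpotent. Thus $a$ is algebraic with a single
eigenvalue, and after subtracting a scalar we may assume that $a$ is
nilpotent.

By (F1), the ideal $\fa$ of $\h+k$ generated by $a$ and $1$ is locally
nilpotent. The enveloping algebra of a finite-dimensional nilpotent Lie
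algebra is noetherian, and its prime ideals are completely prime [D]. So in
each of its quotients the nilpotent elements form a nilpotent ideal. Hence the
nilpotent elements of the associative algebra generated by $\fa$ form a
locally nilpotent ideal ${\cal N}$. It is stable under every derivation $d$,
since $u^n=0$ gives $0=d^n(u^n)\equiv n!(du)^n$ modulo ${\cal N}$. Thus
$\rr=\fa\cap{\cal N}$ is an ideal of $\h+k$ containing $a$. The Lie identity
in (H) holds on $\h+k$, so $A\rr$ is a nil ideal by Lemma 2.2(2). As $A$ is
primitive, $a=0$.
\psp

{\it Step 4. The algebra $\bar\h$ has a nonzero extremal element}. Take
$0\neq b\in\bar\h$. If $\ad b$ has infinite rank, apply $(*)$ to a lift of a
complement of its kernel. This gives a nonzero ad-nilpotent element $[b,x]$ of
$\bar\h$. If $\ad b$ has finite rank, then either it is nilpotent, or it has
an eigenvector with nonzero eigenvalue, which is ad-nilpotent. In all cases
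(F2) gives $0\neq a\in\bar\h$ with $(\ad a)^3=0$.

The Jordan algebra $J=\bar\h/\ker(\ad a)^2$ is nonzero and nondegenerate.
Multiplication by $x$ in $J$ is induced by $\frac12\ad[x,a]$. So by $(*)$,
every subspace of $J$ of dimension greater than $\rho$ contains an $x\neq0$
with $x^{2l}=0$. Apply this to the span of $v,v^2,\dots,v^{\rho+1}$ for
$v\in J$. We find that $v$ is algebraic, and that $v^{2l(\rho+1)}=0$ if $v$ is
nilpotent. Likewise, $J$ has at most $\rho$ nonzero pairwise orthogonal
idempotents.

By (F4), $J$ is not nil, so it has a primitive idempotent $u$. The algebra
$U_uJ$ is nondegenerate, because $U_v=U_uU_vU_u$ for $v\in U_uJ$. Since $k$ is
algebraically closed, each of its elements is a multiple of $u$ plus a
nilpotent. By (F4), $U_uJ=ku$. By (F3), $w=(\ad a)^2u$ is nonzero and
extremal.
\psp

{\it Step 5. The contradiction}. Take the grading of $\bar\h$ given by (F5).
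The components $\bar\h_i$ with $i\neq0$ generate a perfect ideal ${\cal I}$,
which contains $sl_2$. Both $w$ and $w'$ are extremal. For
$v\in\bar\h_{\pm1}$, the automorphisms $\exp(t\ad v)$ show that $[v,w]$ and
$[v,w']$ lie in the span of the extremal elements. Since
$\bar\h_1=[\bar\h_{-1},w]$ and $\bar\h_{-1}=[\bar\h_1,w']$, (F5) shows that
${\cal I}$ is locally finite. By Lemma 2.3, ${\cal I}$ has a
finite-dimensional simple quotient $\mathfrak s$.

A perfect ideal is stable under derivations. So the preimage $\tilde{\cal I}$
of ${\cal I}$ in $\n$ is an ideal of $\g$. By Corollary 4.3, the kernel of
$\tilde{\cal I}\to\mathfrak s$ is $\g$-stable. Thus $\mathfrak s$ is a
finite-dimensional $\g$-module, on which $\tilde{\cal I}\subset\g$ acts
nontrivially. This contradicts Lemma 2.5, and Theorem 5.1 is proved.
\epf

Let $S_n$, $H_{2n}$ and $K_{2n+1}$ be the Lie algebras of formal vector fields
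that preserve a volume form $(n\geq2)$, a symplectic form and a contact
structure, respectively.
\psp

{\bf Theorem 5.2}. {\it Let $L$ be a simple Lie algebra of characteristic 0,
with centroid $\Gamma$ and with a nontrivial identity of degree $q$.}

(1) {\it For some algebraically closed field $K\supset\Gamma$, the algebra
$K\otimes_\Gamma L$ is either finite-dimensional, of dimension bounded in
terms of $q$, or isomorphic to a dense subalgebra of one of
$W_n,S_n,H_{2n},K_{2n+1}$ over $K$, with $n\leq q$. If $\Gamma$ is uncountable
and algebraically closed and $\dim_\Gamma L<|\Gamma|$, one can take
$K=\Gamma$.}

(2) {\it $L$ has the same identities as the corresponding algebra in (1), and
its codimensions are exponentially bounded. In particular, only finitely many
varieties are generated by a simple Lie algebra with an identity of degree
$q$.}
\psp

{\it Proof}. In Theorem 5.1(b) we may take $K$ algebraically closed. Under the
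additional hypothesis in (1), consider the $\Gamma$-algebra generated by the
coefficients of a $\Gamma$-linear embedding $L\to W_n(K)$ and by the inverse
of one nonzero coefficient. It maps onto $\Gamma$, which gives an embedding
$L\to W_n(\Gamma)$. So (b) holds with $K=\Gamma$.

Suppose that $K\otimes_\Gamma L$ is infinite-dimensional, and let $G$ be a
maximal subalgebra of finite codimension. The terms of the filtration (2.4)
have finite codimension and zero intersection, and the completion is a
primitive linearly compact Lie algebra. By Cartan's classification [Gu], it is
one of $W_n,S_n,H_{2n},K_{2n+1}$, or the extension of $S_n$ or $H_{2n}$ by the
Euler field. These two extensions have no perfect dense subalgebra. Each of
the other four algebras contains $sl_n$, so the bounds in (1) follow as in the
proof of Lemma 2.3.

Extension of scalars and completion do not change identities. Finally, a
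multilinear Lie polynomial of degree $m$ on $W_n$ is given by differential
monomials of total order $m-1$, and their number is at most
$n^{m+1}2^{(n+1)m}$. This proves (2).
\epf

For example, a simple complex Lie algebra of countable dimension has centroid
$\mathbb C$. So it satisfies a nontrivial identity if and only if it has a
proper subalgebra of finite codimension.

\vspace{0.8cm}

\noindent{\Large\bf References}

\begin{description}

\item[{[A]}] S. A. Amitsur, Algebras over infinite fields, {\it Proc. Amer.
Math. Soc.} {\bf 7} (1956), 35--48.

\item[{[AH]}] T. Ananyan and M. Hochster, Small subalgebras of polynomial
rings and Stillman's conjecture, {\it J. Amer. Math. Soc.} {\bf 33} (2020),
291--309.

\item[{[BS]}] Yu. A. Bahturin and H. Strade, Locally finite-dimensional simple
Lie algebras, {\it Russian Acad. Sci. Sb. Math.} {\bf 81} (1995), 137--161.

\item[{[BMS]}] J. P. Bell, B. W. Madill and F. Shinko, Differential polynomial
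rings over rings satisfying a polynomial identity, {\it J. Algebra} {\bf 423}
(2015), 28--36.

\item[{[B]}] R. J. Blattner, Induced and produced representations of Lie
algebras, {\it Trans. Amer. Math. Soc.} {\bf 144} (1969), 457--474.

\item[{[CSUW]}] A. M. Cohen, A. Steinbach, R. Ushirobira and D. Wales, Lie
algebras generated by extremal elements, {\it J. Algebra} {\bf 236} (2001),
122--154.

\item[{[D]}] J. Dixmier, {\it Enveloping Algebras}, Amer. Math. Soc., 1996.

\item[{[ESS]}] D. Erman, S. V. Sam and A. Snowden, Big polynomial rings and
Stillman's conjecture, {\it Invent. Math.} {\bf 218} (2019), 413--439.

\item[{[F]}] A. Fern\'andez L\'opez, {\it Jordan Structures in Lie Algebras},
Amer. Math. Soc., 2019.

\item[{[FGG]}] A. Fern\'andez L\'opez, E. Garc\'{\i}a and M. G\'omez Lozano,
The Jordan algebras of a Lie algebra, {\it J. Algebra} {\bf 308} (2007),
164--177.

\item[{[G1]}] A. N. Grishkov, Local nilpotency of an ideal of a Lie algebra
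generated by an element of order two, {\it Sibirsk. Mat. Zh.} {\bf 23} (1982),
181--183.

\item[{[G2]}] A. N. Grishkov, On the growth of varieties of Lie algebras,
{\it Mat. Zametki} {\bf 44} (1988), 51--54.

\item[{[Gu]}] V. Guillemin, Infinite dimensional primitive Lie algebras,
{\it J. Differential Geom.} {\bf 4} (1970), 257--282.

\item[{[K]}] I. Kaplansky, Rings with a polynomial identity, {\it Bull. Amer.
Math. Soc.} {\bf 54} (1948), 575--580.

\item[{[Ko]}] A. I. Kostrikin, {\it Around Burnside}, Springer, 1990.

\item[{[M]}] O. Mathieu, Classification of simple graded Lie algebras of
finite growth, {\it Invent. Math.} {\bf 108} (1992), 455--519.

\item[{[Mc]}] K. McCrimmon, Jordan algebras of degree 1, {\it Bull. Amer.
Math. Soc.} {\bf 70} (1964), 702.

\item[{[P]}] D. S. Passman, Simple Lie algebras of Witt type, {\it J. Algebra}
{\bf 206} (1998), 682--692.

\item[{[PR]}] G. Pogudin and Yu. P. Razmyslov, Prime Lie algebras satisfying
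the standard Lie identity of degree 5, {\it J. Algebra} {\bf 468} (2016),
182--192.

\item[{[R1]}] Yu. P. Razmyslov, Simple Lie algebras satisfying the standard
Lie identity of degree 5, {\it Math. USSR-Izv.} {\bf 26} (1986), 553--590.

\item[{[R2]}] Yu. P. Razmyslov, Simple Lie algebras in varieties generated by
Lie algebras of Cartan type, {\it Math. USSR-Izv.} {\bf 31} (1988), 541--573.

\item[{[R3]}] Yu. P. Razmyslov, {\it Identities of Algebras and Their
Representations}, Amer. Math. Soc., 1994.

\item[{[SXZ]}] Y. Su, X. Xu and H. Zhang, Derivation-simple algebras and the
structures of generalized Lie algebras of Witt type, arXiv:math/0001178.

\item[{[X]}] X. Xu, New generalized simple Lie algebras of Cartan type over a
field with characteristic 0, {\it J. Algebra} {\bf 224} (2000), 23--58.

\item[{[Z1]}] E. I. Zelmanov, Absolute zero-divisors and algebraic Jordan
algebras, {\it Siberian Math. J.} {\bf 23} (1982), 841--854.

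\item[{[Z2]}] E. I. Zelmanov, Lie algebras with an algebraic adjoint
representation, {\it Math. USSR-Sb.} {\bf 49} (1984), 537--552.

\item[{[Z3]}] E. I. Zelmanov, On Engel Lie algebras, {\it Siberian Math. J.}
{\bf 29} (1988), 777--781.

\item[{[ZK]}] E. I. Zelmanov and A. I. Kostrikin, A theorem on sandwich
algebras, {\it Trudy Mat. Inst. Steklov.} {\bf 183} (1990), 106--111.

\end{description}
\end{document}
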